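\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[A uniqueness threshold for the porous medium equation]{A sharp uniqueness threshold for the porous medium equation with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the Cauchy--Dirichlet problem for $\partial_t\rho=\div(A\nabla\rho^m)$ has at most one bounded non-negative weak solution, the real elliptic matrix $A$ being only measurable in time and space. Let the numerical range of $A$ lie in a sector of half-angle $\vartheta$. If $|m-1|\le\cos\vartheta$, then solutions on Lipschitz domains are unique and contract in $L^1$. If $|m-1|>\cos\vartheta$, then in every dimension $n\ge2$ there is such a matrix for which one initial datum has a continuum of solutions. For symmetric coefficients, uniqueness therefore holds in general exactly when $m\le2$. Our approach regards the time derivative as a skew-symmetric form of the same order as the elliptic part.
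\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of the porous medium equation $\partial_t\rho=\Delta\rho^m$ rests on three facts: weak solutions exist, they are H\"older continuous, and they are unique \cite{Va}. In a medium that changes in space and time, the problem reads
\begin{equation}\label{eq:pme}
\partial_t\rho=\div\big(A(t,x)\nabla\rho^m\big)\ \text{ in }(0,T)\times\Omega,\qquad \rho=0\ \text{ on }(0,T)\times\partial\Omega,
\end{equation}
where $m>0$ and $A$ is real, bounded and elliptic. Existence and continuity are known to survive when $A$ is merely measurable \cite{AL,DF,PV}. This article is about the third fact.

For $m=1$ one tests the equation for the difference of two solutions with that difference. For $m\neq1$, the quantities under the time derivative and under the gradient are not the same, and the available arguments need further assumptions. Alt and Luckhaus \cite{AL} obtained uniqueness among solutions with an integrable time derivative, and for symmetric $A$ under a one-sided bound on $\partial_tA$. Otto \cite{Ot} removed the condition on the solutions by doubling the time variable, for coefficients that do not depend on time. One can also stay away from the degenerate value: the comparison principle of B\"ogelein and Strunk \cite{BS} asks for lateral data with a positive lower bound. Duality arguments call for $L^2$ bounds on time derivatives, which fail already for linear equations \cite{BMV,Ni}. As far as we know, uniqueness for \eqref{eq:pme} with coefficients measurable in time has remained open for every $m\ne1$, even when $A$ is symmetric.

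We start from the viewpoint that Auscher and Egert \cite{AE} developed for linear equations from an observation of Kaplan \cite{Ka}. On the space $L^2_tH^1_x\cap H^{1/2}_tL^2_x$, the time derivative is a bounded skew-symmetric form of the same strength as the elliptic part. It becomes coercive when tested against the Hilbert transform in time of the solution.

If \eqref{eq:pme} is written for $u=\rho^m$, then this form carries the weight $u^{1/m-1}$. Heuristically, a medium that oscillates at the parabolic scale thus has an effective conductivity that depends on the size of $u$. Should the conductivity grow fast enough as $u$ decreases, a smaller solution would lose more mass through the boundary than a larger one. The Dirichlet condition would then no longer determine the outflow. We show that this happens, and we find the exact point at which it starts.

Let $\vartheta\in[0,\pi/2)$ be the half-angle of a sector containing the numerical range of $A$, so that $\vartheta=0$ means that $A$ is symmetric. Our conclusion is that in dimension $n\ge2$ uniqueness holds for all such $A$ and all bounded Lipschitz domains if and only if
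\[
|m-1|\le\cos\vartheta .
\]
The two implications are Theorems~\ref{thm:unique} and~\ref{thm:nonunique}. We comment on their content and on the origin of the ingredients.

\medskip
\paragraph{\itshape Uniqueness without regularity in time}
In the range above we prove the $L^1$ contraction principle, with no restriction on the ellipticity ratio. If $m<2$, the open set may be arbitrary. The proof perturbs the $L^1$ distance into the functionals $\int|\rho_1^\alpha-\rho_2^\alpha|^k$. These were introduced by Chmaycem, Jazar and Monneau \cite{CJM}, who showed that they decrease in time for $A=\mathrm{Id}$, $0<m<2$ and suitable exponents. They are singular where one solution vanishes. The main work is to control the region where one solution is much smaller than the other.

\medskip
\paragraph{\itshape Hidden coercivity for a nonlinear time derivative}
Testing with the Hilbert transform still produces a positive quantity when the time derivative acts on a monotone function of the unknown (Lemma~\ref{lem:hidden}). This gives a chain rule for pairs of solutions, for which difference quotients as in \cite{AL} could also be used. We need its full strength at the critical exponent $m=2$. There, estimates of the time derivative in the dual of the energy space have no decay, whereas half-order derivatives gain a power (Proposition~\ref{prop:sep}).

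\medskip
\paragraph{\itshape Non-uniqueness among classical solutions}
In our counterexample the coefficients and the solutions are smooth inside the cylinder. The solutions are continuous up to the boundary and have finite energy, and their mass decreases at any prescribed rate in an interval. Hence, no entropy condition in the interior can select one of them. By reflection, uniqueness also fails for sign-changing solutions on $\R^n$. The dependence of homogenized coefficients on the solution was found by Akagi and Oka \cite{AO}. Our mechanism is related to non-uniqueness for elliptic equations whose coefficients depend irregularly on the unknown \cite{AC}.

\medskip
We do not decide the case $n=1$, $m>2$, nor the case $m=2$ on open sets without any boundary regularity.

\section{Uniqueness on bounded open sets}

In this section $\Omega\subset\R^n$, $n\ge1$, is bounded and open, $0<T<\infty$ and $m>0$. Double integrals are taken over time and $\Omega$, and $\|\cdot\|_r$ is the $L^r$ norm in both variables.

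\subsection{Coefficients and weak solutions}

We fix $\vartheta\in[0,\pi/2)$ and set $\tau:=\tan\vartheta$. The matrix $A$ is real and measurable on $(0,T)\times\Omega$, and satisfies the following almost everywhere.
\begin{itemize}
\item[(A1)] There are $\lambda,\Lambda>0$ with $A\xi\cdot\xi\ge\lambda|\xi|^2$ and $|A\xi|\le\Lambda|\xi|$ for all $\xi\in\R^n$.
\item[(A2)] $|\operatorname{Im}(Az\cdot\bar z)|\le\tau\operatorname{Re}(Az\cdot\bar z)$ for all $z\in\mathbb C^n$.
\end{itemize}
Note that (A1) implies (A2) for some $\vartheta$. Condition (A2) passes from $A$ to $B^{\top}AB$ for any real, possibly rectangular, matrix $B$. If $A^s$ and $A^a$ are the symmetric and skew-symmetric parts of $A$, it says that the Hermitian matrices $\tau A^s\pm iA^a$ are non-negative. For a $2\times2$ matrix with $A^s\ge0$, it is therefore equivalent to
\begin{equation}\label{eq:sector}
|A_{12}-A_{21}|\le2\tau\sqrt{\det A^s}.
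\end{equation}

\begin{defn}\label{def:sol}
A \emph{weak solution} of \eqref{eq:pme} is a bounded non-negative function $\rho\in C([0,T];L^1(\Omega))$ such that $u:=\rho^m\in L^2(0,T;H^1_0(\Omega))$ and $\partial_t\rho=\div(A\nabla u)$ in the sense of distributions.
\end{defn}

For a weak solution we set
\[
\xi:=u^{-1/2}\nabla u\ \text{ on }\{u>0\},\qquad \xi:=0\ \text{ on }\{u=0\},\qquad e:=|\xi|^2 .
\]
On $\{u>0\}$ we write $\nabla\rho:=m^{-1}\rho\,u^{-1/2}\xi$, in accordance with the chain rule.

From now on $\rho_1,\rho_2$ are two weak solutions, both bounded by $L$, with associated quantities $u_i,\xi_i,e_i$. Constants $C$ may depend on the data above, on the solutions and on fixed cut-off functions. They never depend on the parameters $a,b,\eps$ below. We also fix a smooth $\eta\colon\R\to[0,1]$ with $\eta=0$ on $(-\infty,\frac12]$, $\eta'>0$ on $(\frac12,4)$ and $\eta=1$ on $[4,\infty)$.

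\subsection{Hidden coercivity}

Let $D_t^{1/2}$ and $H_t$ be the Fourier multipliers in time with symbols $|\sigma|^{1/2}$ and $i\sigma/|\sigma|$, so that
\begin{equation}\label{eq:hilbert}
H_t\varphi(t)=\frac1\pi\int_0^\infty\frac{\varphi(t+h)-\varphi(t-h)}{h}\,dh .
\end{equation}
We shall meet equations
\begin{equation}\label{eq:linear}
\partial_tw=\div F+f\quad\text{in }\mathcal D'(\R\times\Omega)
\end{equation}
with real $w,F\in L^2$ and $f\in L^r$, $r\in\{1,2\}$, all compactly supported in time. By density and truncation, they can be tested with any $\psi\in L^2(\R;H^1_0)\cap L^{r'}$ such that $\partial_t\psi\in L^2$.

\begin{lem}\label{lem:hidden}
Assume \eqref{eq:linear}. Let $\varphi\in L^2(\R;H^1_0(\Omega))$ be real with $H_t\varphi\in L^{r'}$, and suppose that the numerator below is non-negative almost everywhere. Then
\[
\frac1{2\pi}\int_\Omega\iint_{\R^2}\frac{(w(t)-w(t'))(\varphi(t)-\varphi(t'))}{|t-t'|^2}\,dt\,dt'\,dx
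\le\|F\|_2\|\nabla\varphi\|_2+\|f\|_r\|H_t\varphi\|_{r'} .
\]
If $w=\varphi$, the left-hand side equals $\|D_t^{1/2}\varphi\|_2^2$.
\end{lem}

\begin{proof}
Let $P_h$ be the convolution in time with the Poisson kernel $h/(\pi(t^2+h^2))$, whose symbol is $\exp(-h|\sigma|)$. Set $\psi:=h^{-1}\int_0^hP_{h'}H_t\varphi\,dh'$. Then
\[
\|\nabla\psi\|_2\le\|\nabla\varphi\|_2,\qquad \|\psi\|_{r'}\le\|H_t\varphi\|_{r'},\qquad -\partial_t\psi=h^{-1}(1-P_h)\varphi .
\]
The quantity $-\iint w\,\partial_t\psi$ is the left-hand side of the claim with $|t-t'|^2+h^2$ in the denominator. We test \eqref{eq:linear} with $\psi$ and let $h\to0$, using monotone convergence. The last assertion follows from Plancherel's formula.
\end{proof}

We write $\Delta_hw(t):=w(t+h)-w(t)$.

\begin{cor}\label{cor:small}
For every compact interval $I\subset(0,T)$,
\[
\liminf_{h\to0^+}\frac1h\sum_{i=1}^2\int_I\int_\Omega\Delta_h\rho_i\,\Delta_hu_i=0 .
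\]
\end{cor}

\begin{proof}
Take a non-negative $\zeta\in C_c^\infty(0,T)$ equal to $1$ near $I$. Apply Lemma~\ref{lem:hidden} with $r=2$ to $w=\zeta\rho_i$ and $\varphi=w^m$. It shows that the non-negative function of $h$ in the statement is integrable near $0$ with respect to $dh/h$.
\end{proof}

\subsection{Integral equalities}

Subscripts on a function of $(\rho_1,\rho_2)$ denote partial derivatives. We call $S\in C^2([0,\infty)^2)$ an \emph{entropy} if there is $a>0$ such that $S_i=0$ whenever $\rho_i\le a$, for $i=1,2$. Then $S_{ij}=0$ unless $\rho_i,\rho_j\ge a$. Hence, $S_i(\rho_1,\rho_2)$ is a $C^1$ function of $(u_1,u_2)$ that vanishes at the origin, and it belongs to $L^2(0,T;H^1_0)$. Below, $S$ and its derivatives are evaluated at the pair of solutions.

\begin{lem}\label{lem:chain}
If $S$ is an entropy and $\zeta\in C_c^\infty((0,T)\times\R^n)$, then
\[
\iint S\,\partial_t\zeta=\sum_{i=1}^2\iint A\nabla u_i\cdot\nabla(\zeta S_i).
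\]
\end{lem}

\begin{proof}
We have $\Delta_h\rho_i(t)=\int_t^{t+h}\div(A\nabla u_i)$ in $H^{-1}(\Omega)$. Pairing this with $(\zeta S_i)(t)$ gives, as $h\to0^+$,
\[
\frac1h\iint\zeta S_i\,\Delta_h\rho_i\to-\iint A\nabla u_i\cdot\nabla(\zeta S_i).
\]
Moreover, $h^{-1}\iint\zeta\,\Delta_hS\to-\iint S\,\partial_t\zeta$. Since $1_{\{\rho\ge a\}}\lesssim m\rho^{m-1}$ for $0<\rho\le L$, Taylor's formula yields, with constants depending on $S$,
\[
\Big|\Delta_hS-\sum_iS_i\Delta_h\rho_i\Big|\lesssim\sum_i|\Delta_h\rho_i|^2\int_0^11_{\{\rho_i+\theta\Delta_h\rho_i\ge a\}}\,d\theta\lesssim\sum_i\Delta_h\rho_i\,\Delta_hu_i .
\]
We conclude by Corollary~\ref{cor:small}.
\end{proof}

If $\zeta$ depends only on time, the lemma reads $\iint\zeta' S=\iint\zeta\,\cQ_S$, with the \emph{dissipation}
\begin{equation}\label{eq:Q}
\cQ_S:=\sum_{i,j}S_{ij}\,A\nabla u_i\cdot\nabla\rho_j=\frac1m\sum_{i,j}M_{ij}\,A\xi_i\cdot\xi_j .
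\end{equation}
Here, with $s:=\log(\rho_1/\rho_2)$,
\begin{equation}\label{eq:M}
M_{ii}=\rho_iS_{ii},\qquad M_{12}=\rho_2\exp(ms/2)\,S_{12},\qquad M_{21}=\rho_1\exp(-ms/2)\,S_{12}.
\end{equation}
For one solution and a smooth function $P$ whose derivative is constant near $0$, the lemma and the equation itself give
\begin{equation}\label{eq:renorm}
\partial_tP(\rho)=\div\big(P'(\rho)A\nabla u\big)-m^{-1}\rho\,P''(\rho)\,A\xi\cdot\xi .
\end{equation}

\subsection{Estimates at one level}

The first estimate is familiar from the theory of renormalized solutions.

\begin{lem}\label{lem:level}
Let $\rho$ be a weak solution. For $a>0$ and $0<\eps\le1$,
\[
\iint_{\{a\le\rho\le2a\}}e\le C,\qquad\iint_{\{\rho\le a\}}|\nabla u|^2\le Ca^m,\qquad\iint\rho^\eps e\le\frac C\eps .
\]
\end{lem}

\begin{proof}
The entropy $S=\int_0^\rho\eta(r/a)\,dr$ satisfies $0\le S\le L$ and $\cQ_S\ge C^{-1}e\,1_{\{a\le\rho\le2a\}}$. We get the first bound on letting $\zeta(t)$ increase to $1_{(0,T)}$ with $\|\zeta'\|_{L^1}\le2$. The other two follow by summing over dyadic levels.
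\end{proof}

We shall work under the following hypothesis.

\medskip
\noindent\textbf{Assumption $\mathbf{(H)}$.} Either $m<2$, or $m=2$ and $\Omega$ is a Lipschitz domain.
\medskip

In the second case we use a classical result \cite{DF,PV}: under (A1), a bounded weak solution with zero lateral data is H\"older continuous on $I\times\overline\Omega$ for every compact interval $I\subset(0,T)$. We set $\ell(a):=1+|\log a|$.

\begin{lem}\label{lem:steps}
Let $\rho$ be a weak solution and $\zeta\in C_c^\infty(0,T)$. Let $g$ be smooth, zero on $[0,\frac14]$ and constant on $[4,\infty)$. For $0<a\le L$, the function $\varphi:=\zeta\,g(\rho/a)$ belongs to $L^2(\R;H^1_0)$ and solves $\partial_t\varphi=\div F+f$ with
\[
\|\varphi\|_\infty\le C,\quad\|\nabla\varphi\|_2\le Ca^{-m/2},\quad\|F\|_2\le Ca^{m/2-1},\quad\|f\|_1\le Ca^{-1}.
\]
If $m=2$ and $\Omega$ is Lipschitz, then also $\|D_t^{1/2}\varphi\|_2^2\le Ca^{-1}\ell(a)$.
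\end{lem}

\begin{proof}
By \eqref{eq:renorm}, we can take
\[
F=\zeta a^{-1}g'(\rho/a)A\nabla u,\qquad f=\zeta'g(\rho/a)-\zeta m^{-1}a^{-2}\rho\,g''(\rho/a)A\xi\cdot\xi .
\]
The four bounds follow from Lemma~\ref{lem:level}. If $\rho$ is H\"older continuous of order $\gamma$, then $|\varphi(t+h)-\varphi(t-h)|\le C\min(1,h^\gamma/a)$. As $\varphi$ is supported in $[0,T]$, formula \eqref{eq:hilbert} gives $\|H_t\varphi\|_\infty\le C\ell(a)$. Now apply Lemma~\ref{lem:hidden} with $w=\varphi$ and $r=1$.
\end{proof}

\subsection{Estimates at separated levels}

The first bound of Lemma~\ref{lem:level} does not improve as $a\to0$, because mass leaves through the boundary. It does improve where the other solution is much larger.

\begin{prop}\label{prop:sep}
Assume $\mathbf{(H)}$ and let $I\subset(0,T)$ be a compact interval. There is $\beta=\beta(m)>0$ such that for $0<b\le a\le L$,
\[
\int_I\int_\Omega e_2\,1_{\{\rho_1\ge a,\ b\le\rho_2\le2b\}}\le C\Big(\frac ba\Big)^\beta\ell(b).
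\]
\end{prop}

\begin{proof}
Take $\zeta\in C_c^\infty(0,T)$ with $1_I\le\zeta\le1$, and set
\[
P(r):=\int_0^r(1-\eta(r'/b))\,dr',\qquad w:=\zeta P(\rho_2),\qquad\varphi:=\zeta\,\eta(\rho_1/a).
\]
By \eqref{eq:renorm},
\[
\partial_tw=\div\big(\zeta P'(\rho_2)A\nabla u_2\big)+\zeta'P(\rho_2)+\zeta\nu,
\]
where $\nu:=\frac{\rho_2}{mb}\,\eta'(\rho_2/b)A\xi_2\cdot\xi_2\ge0$. The integral in the statement is at most $C\iint\zeta\nu\varphi$.

Let $J_h$ be the convolution in time with an even non-negative mollifier, and test the equation with $J_h\varphi$. We have $0\le P\le4b$, and $\|P'(\rho_2)\nabla u_2\|_2\le Cb^{m/2}$ by Lemma~\ref{lem:level}. Lemma~\ref{lem:steps} and Fatou's lemma yield
\begin{equation}\label{eq:sep1}
\iint\zeta\nu\varphi\le C\Big(\frac ba\Big)^{m/2}+Cb+\sup_{h>0}\Big|\iint w\,\partial_tJ_h\varphi\Big| .
\end{equation}
Note that $b\le L\,b/a$. To treat the last term, let $b_j:=2^{-j}b$ and $g(r):=\int_0^r(\eta(2r')-\eta(r'))\,dr'$. Then, with uniform convergence,
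\[
w=\sum_{j\ge0}w_j,\qquad w_j:=b_j\,\zeta\,g(\rho_2/b_j),
\]
and Lemma~\ref{lem:steps} applies to each $w_j/b_j$.

If $m<2$, we test the equation for $\varphi$ with $J_hw_j$ and find
\[
\Big|\iint w_j\,\partial_tJ_h\varphi\Big|\le Ca^{m/2-1}\|\nabla w_j\|_2+Ca^{-1}\|w_j\|_\infty\le C\Big(\frac{b_j}a\Big)^{1-m/2}.
\]
If $m=2$, this bound has no decay, and we use $\partial_t=D_t^{1/2}H_tD_t^{1/2}$ instead:
\[
\Big|\iint w_j\,\partial_tJ_h\varphi\Big|\le\|D_t^{1/2}w_j\|_2\|D_t^{1/2}\varphi\|_2\le C\Big(\frac{b_j}a\Big)^{1/2}\ell(b_j)^{1/2}\ell(a)^{1/2}.
\]
In both cases we sum over $j$ and insert the result into \eqref{eq:sep1}, using $\ell(a)\le C\ell(b)$.
\end{proof}

\subsection{Positivity of the dissipation}

The next statement is pointwise. It is here that the threshold appears.

\begin{lem}\label{lem:algebra}
Assume $|m-1|\le\cos\vartheta$ and $\rho_1,\rho_2>0$. If the numbers $S_{11},S_{22}\ge0$ and $S_{12}=S_{21}$ satisfy
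\[
S_{11}S_{22}\ge S_{12}^2\cosh^2(s/2),
\]
then the expression \eqref{eq:Q} is non-negative.
\end{lem}

\begin{proof}
Let $y:=(m-1)s/2$. By \eqref{eq:M},
\[
M_{12}=\sqrt{\rho_1\rho_2}\,S_{12}\exp(y),\qquad M_{21}=\sqrt{\rho_1\rho_2}\,S_{12}\exp(-y).
\]
Convexity of $\sinh$ on $[0,\infty)$ gives $|\sinh y|\le\cos\vartheta\,|\sinh(s/2)|$, so that
\[
\cosh^2y+\tau^2\sinh^2y=1+\frac{\sinh^2y}{\cos^2\vartheta}\le\cosh^2(s/2).
\]
Thus, the assumption implies $M^s\ge0$ and $\sqrt{\det M^s}\ge\frac\tau2|M_{12}-M_{21}|$. The matrix $N_{ij}:=A\xi_i\cdot\xi_j$ satisfies $N^s\ge0$ and (A2), hence \eqref{eq:sector}. Therefore,
\begin{align*}
\sum_{i,j}M_{ij}N_{ij}&=\operatorname{tr}(M^sN^s)+\tfrac12(M_{12}-M_{21})(N_{12}-N_{21})\\
&\ge2\sqrt{\det M^s\det N^s}-\tau|M_{12}-M_{21}|\sqrt{\det N^s}\ge0.\qedhere
\end{align*}
\end{proof}

\subsection{The contraction principle}

We can now combine the preceding results.

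\begin{thm}[Uniqueness]\label{thm:unique}
Assume \textup{(A1)}, \textup{(A2)} and $|m-1|\le\cos\vartheta$. If $m=2$, assume also that $\Omega$ is Lipschitz. Then for any two weak solutions the function
\[
t\mapsto\int_\Omega(\rho_1(t)-\rho_2(t))_+\,dx
\]
is non-increasing on $[0,T]$. In particular, a weak solution is determined by its initial value.
\end{thm}

\begin{proof}
Assumption $\mathbf{(H)}$ holds. By continuity in time, it suffices to prove that
\begin{equation}\label{eq:goal}
\iint\zeta'\,(\rho_1-\rho_2)_+\ge0
\end{equation}
for a fixed non-negative $\zeta\in C_c^\infty(0,T)$.

\step{Step 1: Approximation of the positive part.}
For small $\eps>0$ let
\[
\alpha:=1-\eps,\qquad k:=\frac{1+\eps}{1-\eps}\in(1,2),\qquad s_0:=\eps^{-1/2},\qquad\delta:=\exp(-\eps^{-2}).
\]
Fix a smooth $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\[
Z:=\rho_1^\alpha-\chi(s-s_0)\rho_2^\alpha,\qquad E:=Z_+^k,\qquad S:=\eta(\rho_1/\delta)\,E,
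\]
where $Z=\rho_1^\alpha$ if $\rho_2=0$, and $S=0$ if $\rho_1=0$. Then $Z>0$ exactly when $\rho_1>\rho_2$. As $\eps\to0$, the function $S$ tends to $(\rho_1-\rho_2)_+$ pointwise and boundedly. We define $\cQ_S$ and $\cQ_E$ by \eqref{eq:Q} on $\{\rho_1>\rho_2\}$ and by zero elsewhere.

\step{Step 2: Proof of $\iint\zeta'S\ge\iint\zeta\cQ_S$.}
The function $S$ fails to be an entropy only because it is not $C^2$ on the diagonal. For $N\ge1$ let $\Gamma_N$ vanish on $(-\infty,0]$ and satisfy $\Gamma_N''(z)=k(k-1)z^{k-2}\eta(Nz)$ for $z>0$, with $\Gamma_N(0)=\Gamma_N'(0)=0$. Then $S^N:=\eta(\rho_1/\delta)\Gamma_N(Z)$ is an entropy. As $N\to\infty$, we have $S^N\to S$ boundedly and $\cQ_{S^N}\to\cQ_S$ almost everywhere. By Lemma~\ref{lem:chain} and Fatou's lemma, it suffices to show that
\[
\cQ_{S^N}\ge-C_\eps\big(|\nabla u_1|^2+|\nabla u_2|^2\big)
\]
uniformly in $N$.

The coefficients of this quadratic form are uniformly bounded, except for the term that contains $\Gamma_N''(Z)$ in the region $0<s<s_0$. That term equals
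\[
m\,\eta(\rho_1/\delta)\,\Gamma_N''(Z)\,A\Big(\rho_1^{m-1}\nabla Z+(\rho_1^{m-1}-\rho_2^{m-1})\nabla\rho_2^\alpha\Big)\cdot\nabla Z .
\]
Its first part is non-negative. On its support both solutions are bounded from below, so $|\rho_1^{m-1}-\rho_2^{m-1}|\le C_\eps Z$. As $Z\Gamma_N''(Z)$ is uniformly bounded, the claim follows.

\medskip
It remains to prove that $\liminf_{\eps\to0}\iint\zeta\cQ_S\ge0$. We write $\cQ_S=\eta(\rho_1/\delta)\cQ_E+\mathcal R$ and estimate the two terms from below.

\step{Step 3: The term $\cQ_E$ for $0<s\le s_0$.}
Let $X:=\rho_1^\alpha$ and $Y:=\rho_2^\alpha$, so that $Z=X-Y$. Using $k\alpha=1+\eps$ and $(k-1)\alpha=2\eps$, we compute
\begin{align*}
\rho_1^2E_{11}&=\eps(1+\eps)Z^{k-2}X(X+Y),\\
\rho_2^2E_{22}&=\eps(1+\eps)Z^{k-2}Y(X+Y),\\
\rho_1\rho_2E_{12}&=-2\eps(1+\eps)Z^{k-2}XY .
\end{align*}
Hence, $E_{11}E_{22}=E_{12}^2\cosh^2(\alpha s/2)$. Lemma~\ref{lem:algebra} applies once $E_{11}$ and $E_{22}$ are multiplied by $r:=\cosh(s/2)/\cosh(\alpha s/2)$. This gives
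\[
\cQ_E\ge-C(r-1)(\rho_1E_{11}e_1+\rho_2E_{22}e_2).
\]
Since $\log r=\int_{\alpha s/2}^{s/2}\tanh$ and $\eps s\le1$, we have $r-1\le\eps s\min(s,1)$. Moreover, $\rho_2^\eps\le\rho_1^\eps\le3\rho_2^\eps$ and $C^{-1}\min(s,1)\le Z/X\le1$, so that $\rho_iE_{ii}\le C\eps\rho_i^\eps/\min(s,1)$. Altogether,
\[
\cQ_E\ge-C\eps^{3/2}(\rho_1^\eps e_1+\rho_2^\eps e_2).
\]
By Lemma~\ref{lem:level}, the integral of the right-hand side is $O(\eps^{1/2})$.

\step{Step 4: The term $\cQ_E$ for $s>s_0$.}
If $s\ge s_0+1$, which includes the case $\rho_2=0$, then $E=\rho_1^{1+\eps}$ and $\cQ_E\ge0$. If $s_0<s<s_0+1$, then $E=\rho_1^{1+\eps}h(s)$, where
\[
h(s)=\big(1-\chi(s-s_0)\exp(-\alpha s)\big)^k,\qquad|h'|+|h''|\le C\exp(-s).
\]
In this region,
\begin{align*}
\rho_1^2E_{11}&=\rho_1^{1+\eps}\big(\eps(1+\eps)h+(1+2\eps)h'+h''\big),\\
\rho_2^2E_{22}&=\rho_1^{1+\eps}(h'+h''),\\
\rho_1\rho_2E_{12}&=-\rho_1^{1+\eps}\big((1+\eps)h'+h''\big).
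\end{align*}
As $m\le2$, the coefficients \eqref{eq:M} for $E$ satisfy
\[
M_{11}\ge-C\rho_1^\eps\exp(-s_0),\qquad |M_{12}|+|M_{21}|+|M_{22}|\le C\rho_1^\eps .
\]
Young's inequality gives
\[
\cQ_E\ge-C\eps^2\rho_1^\eps e_1-C\eps^{-2}e_2 .
\]
The integral of the first term is $O(\eps)$ by Lemma~\ref{lem:level}.

The second term matters only on $\{s_0<s<s_0+1,\ \rho_1\ge\delta/2\}$. This set is covered by $O(\eps^{-2})$ sets of the form $\{\rho_1\ge a,\ b\le\rho_2\le2b\}$ with $a=b\exp(s_0)\le L$ and $\ell(b)\le C\eps^{-2}$. By Proposition~\ref{prop:sep}, its contribution is $O(\eps^{-6}\exp(-\beta\eps^{-1/2}))$, which tends to $0$.

\step{Step 5: The term $\mathcal R$ and conclusion.}
This term collects the derivatives of $\eta(\rho_1/\delta)$ and is supported in $\{\delta/2\le\rho_1\le4\delta,\ s>0\}$. We have $E\le\rho_1^{1+\eps}$ and $|E_1|+|E_2|\le C\rho_1^\eps$, and $E_2=0$ for $s\ge s_0+1$. From \eqref{eq:M} and $m\le2$, we obtain
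\[
|\mathcal R|\le C\delta^\eps\big(e_1+e_2\,1_{\{0<s\le s_0+1\}}\big)1_{\{\delta/2\le\rho_1\le4\delta\}} .
\]
Here $\rho_2$ ranges over $O(s_0)$ dyadic levels. Hence, by Lemma~\ref{lem:level},
\[
\iint|\mathcal R|\le Cs_0\delta^\eps=C\eps^{-1/2}\exp(-1/\eps).
\]
All errors tend to $0$ with $\eps$, and \eqref{eq:goal} follows from Steps~1 and~2.
\end{proof}

\section{Non-uniqueness}

Throughout this section we assume $n\ge2$ and $|m-1|>\cos\vartheta$. We work with $u=\rho^m$ and set
\[
q:=1/m,\qquad b(u):=u^q,\qquad\cP u:=\partial_tb(u)-\div(A\nabla u).
\]
The construction is carried out on $\Sigma:=(0,4)\times\T^{n-1}$, where $\T=\R/2\pi\mathbb Z$, with points $(x,y)$. Only $x$ and $y_1$ play a role. The $2\times2$ matrices below are completed by the identity in the remaining directions.

\subsection{The cell}

For a parameter $\gamma>0$ and $z\in\T$, let
\[
r(z):=\gamma\sin z,\qquad p(z):=\gamma\sin z+2\tau\cos z .
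\]
Given $c\ge0$ and $d>0$, define
\begin{equation}\label{eq:cell}
A[c,d](z):=\begin{pmatrix}d+c^2\big(pr+(1+\tau^2)\cos^2z\big)&cp\\ cr&1\end{pmatrix}.
\end{equation}
Its symmetric part has determinant $d+c^2\cos^2z$, and $A_{12}-A_{21}=2c\tau\cos z$. Hence, (A2) holds by \eqref{eq:sector}. Also (A1) holds uniformly as long as $c$, $d$ and $1/d$ stay bounded.

We shall see that when this cell travels with frequency $\omega$, its effective conductivity in the direction $x$ is $d+c^2K(\omega)$, where
\begin{equation}\label{eq:K}
K(\omega):=\frac12\Big(1+\tau^2+\frac{\gamma^2\omega^2-2\tau\gamma\omega}{1+\omega^2}\Big)=\frac12\Big(1+\frac{(\gamma\omega-\tau)^2+\tau^2\omega^2}{1+\omega^2}\Big).
\end{equation}
The assumption on $m$ is used only in the following lemma.

\begin{lem}\label{lem:cell}
There are $\gamma>0$, $\omega_0>0$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:reverse}
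\kappa\,K(\kappa^{q-1}\omega_0)>K(\omega_0).
\end{equation}
\end{lem}

\begin{proof}
As $\gamma\to\infty$, we have $2K(w/\gamma)\to K_\infty(w):=1+(w-\tau)^2$. It therefore suffices to prove \eqref{eq:reverse} for $K_\infty$ and some $w>0$ in place of $\omega_0$. Write $w=\tau+\tan\phi$ with $\phi\in(-\vartheta,\pi/2)$. Then
\[
\frac{wK_\infty'(w)}{K_\infty(w)}=\tau\sin2\phi+2\sin^2\phi=1-\frac{\cos(2\phi+\vartheta)}{\cos\vartheta},
\]
and consequently
\[
m\,\frac{d}{d\kappa}\Big|_{\kappa=1}\log\big(\kappa K_\infty(\kappa^{q-1}w)\big)=1+(m-1)\frac{\cos(2\phi+\vartheta)}{\cos\vartheta}.
\]
The cosine in the numerator takes all values in $(-1,1)$. Since $|m-1|>\cos\vartheta$, the derivative is negative for some $w$. We take $\kappa<1$ close to $1$.
\end{proof}

We fix these three parameters.

\subsection{Two-scale expansion}

The following is a classical expansion in the manner of \cite{BLP}. The point to retain is that the frequency seen by the solution is $\nu b'(U)$.

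\begin{lem}\label{lem:expansion}
Let $I$ be a compact interval and $\nu>0$. Let $c\ge0$, $d>0$ and $U>0$ be smooth functions on $I$, with $c=0$ near the endpoints. For integers $N\ge1$ consider the coefficients
\[
A=A[c(x),d(x)](Ny_1-N^2\nu t).
\]
For large $N$ there are smooth positive functions $u_N$ on $\R\times I\times\T^{n-1}$, equal to $U(x)$ for $x\notin\operatorname{supp}c$, such that as $N\to\infty$, uniformly,
\[
u_N\to U,\qquad\cP u_N\to-\Big(\big(d+c^2K(\nu b'(U))\big)U'\Big)' .
\]
\end{lem}

\begin{proof}
Set $z=Ny_1-N^2\nu t$ and $\omega(x):=\nu b'(U(x))$. We look for
\[
u=U(x)+N^{-1}\phi_1(x,z)+N^{-2}\phi_2(x,z).
\]
The two non-zero components of $A\nabla u$ are
\[
J_2=cr\,\partial_xu+N\partial_zu,\qquad J_1=cp\,J_2+\big(d+c^2(1+\tau^2)\cos^2z\big)\partial_xu,
\]
and $\cP u=-N\partial_z\big(N\nu b(u)+J_2\big)-\partial_xJ_1$.

The terms of order $N$ in $\cP u$ cancel if $\omega\phi_1+\partial_z\phi_1+crU'=0$. This holds for
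\[
\phi_1:=\gamma cU'\,\frac{\cos z-\omega\sin z}{1+\omega^2}.
\]
Then $J_2=-\omega\phi_1+O(N^{-1})$, and the leading part of $J_1$ is
\[
J:=-cp\,\omega\phi_1+\big(d+c^2(1+\tau^2)\cos^2z\big)U' .
\]
The means of $p\cos z$ and $p\sin z$ are $\tau$ and $\gamma/2$. By \eqref{eq:K}, the mean of $J$ in $z$ is therefore $\bar J=(d+c^2K(\omega))U'$. Expanding one order further, we find
\[
\cP u=-(\omega\partial_z+\partial_z^2)\phi_2-\partial_z\Big(\frac\nu2b''(U)\phi_1^2+cr\,\partial_x\phi_1\Big)-\partial_xJ+O(N^{-1}).
\]
The operator $\omega\partial_z+\partial_z^2$ is invertible on trigonometric polynomials of mean zero. So we can choose $\phi_2$, smooth in $x$, such that the right-hand side becomes $-\bar J'+O(N^{-1})$. Both $\phi_1$ and $\phi_2$ vanish outside the support of $c$.
\end{proof}

\subsection{Barriers}

We next build a subsolution that lies below a supersolution and yet has the larger outflow. Let $\mathsf R$ be the reflection that changes the sign of the first coordinate, and set $\bar x:=\min(x,4-x)$.

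\begin{prop}\label{prop:barriers}
There exist $T>0$, $\delta\in(0,\frac12)$, a smooth matrix $A$ on $[0,T]\times\Sigma$ satisfying \textup{(A1)} and \textup{(A2)}, smooth functions $u_\pm$ on $[0,T]\times\Sigma$, and $u_0\in C^\infty(\overline\Sigma)$ with the following properties.
\begin{enumerate}
\item The functions $u_\pm$ and $u_0$ are even about $x=2$, and $A(t,4-x,y)=\mathsf RA(t,x,y)\mathsf R$.
\item $C^{-1}\bar x\le u_-<u_0<u_+\le C\bar x$.
\item $\cP u_-<0<\cP u_+$.
\item Near $x=x_j:=(1-\delta)^j$, $j\ge1$, we have $A=\operatorname{diag}(d(x),1,\dots,1)$, and at $x=x_j$,
\[
d\,\partial_xu_+<1<1+\delta<d\,\partial_xu_- .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The oscillations are placed in the layers $I_j:=[x_{j+1},x_j]$, $j\ge0$.

\step{Step 1: The profiles on $(0,1]$.}
Let $\chi\colon(0,1]\to[0,1]$ be smooth, zero near each $x_j$, and such that $|\{\chi\ne1\}\cap I_j|\le\delta|I_j|$. Set
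\[
F_+:=1-\delta x,\qquad F_-:=1+\delta+\delta x,\qquad R:=1+(\kappa^{-1}-1)\chi^2,
\]
and
\[
U_+(x):=x,\qquad U_-(x):=\int_0^x\frac{F_-}{RF_+}.
\]
The integrand is bounded, and it equals $\kappa+O(\delta)$ where $\chi=1$. Since $|\{\chi\ne1\}\cap(0,x)|\le2\delta x$, we get $U_-(x)/x=\kappa+O(\delta)$ uniformly on $(0,1]$.

On $I_j$ let $\nu_j:=\omega_0/b'(x_j)$ and $K_\pm:=K(\nu_jb'(U_\pm))$. As $\delta\to0$, we have $K_+\to K(\omega_0)$ and $K_-\to K(\kappa^{q-1}\omega_0)$, uniformly in $x$ and $j$. Let $\kappa_1:=(1+\kappa)/2$. By \eqref{eq:reverse}, we can fix $\delta$ and $\mu>0$ such that on $(0,1]$,
\begin{equation}\label{eq:margin}
K_-\ge(\kappa^{-1}+\mu)K_+,\qquad\tfrac\kappa2x<U_-<\kappa_1x .
\end{equation}

\step{Step 2: The amplitudes.}
Define
\[
c:=\chi\Big(\frac{(\kappa^{-1}-1)F_+}{K_--K_+}\Big)^{1/2},\qquad d:=F_+-c^2K_+ .
\]
Both are smooth on $(0,1]$, because $\chi$ vanishes near the endpoints of the layers. By \eqref{eq:margin} and $K\ge\frac12$, the function $c$ is bounded and
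\[
\frac{\mu F_+}{\kappa^{-1}-1+\mu}\le d\le1 .
\]
By construction, $d+c^2K_+=F_+$ and $d+c^2K_-=RF_+$. In other words,
\begin{equation}\label{eq:flux}
(d+c^2K_\pm)\,U_\pm'=F_\pm,\qquad -F_\pm'=\pm\delta .
\end{equation}

\step{Step 3: The oscillations.}
On $I_j$ we apply Lemma~\ref{lem:expansion} to $U_+$ and to $U_-$, with $\nu=\nu_j$ and a common $N=N_j$. This defines $A$ and $u_\pm$ there. By \eqref{eq:margin} and \eqref{eq:flux}, we can take $N_j$ so large that
\[
\pm\cP u_\pm\ge\delta/2,\qquad\tfrac\kappa2x<u_-<\kappa_1x<u_+<2x .
\]
Near each $x_j$ we have $c=0$ and $u_\pm=U_\pm$. Hence, the pieces fit together smoothly, and (4) follows from \eqref{eq:flux}. The ellipticity constants do not depend on the $N_j$. We set $u_0:=\kappa_1x$ for $x\le1$, and define all objects for $x\ge3$ by the symmetry in (1).

\step{Step 4: The region $1\le x\le3$.}
Extend $d$, $U_\pm$ and $u_0$ to smooth positive functions of $x$, even about $2$, with $U_-<u_0<U_+$. Let $A:=\operatorname{diag}(d,1,\dots,1)$ in this region. By continuity, $\mp(dU_\pm')'\ge\delta/2$ on some interval $[1,x_*]$ with $1<x_*<2$. Let $\psi(x)\in[0,1]$ be smooth, even about $2$, zero near $x=1$, and equal to $1$ on $[x_*,2]$. For $u_\pm:=U_\pm\pm Bt\psi$ we find
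\[
\pm\cP u_\pm=B\psi\,b'(u_\pm)\mp(dU_\pm')'-Bt(d\psi')' .
\]
As long as $BT\le\frac12\min_{[1,3]}U_-$, the factor $b'(u_\pm)$ has a positive lower bound independent of $B$. We first choose $B$ large, to get positivity on $[x_*,2]$. We then choose $T$ small, to get it on $[1,x_*]$.
\end{proof}

\subsection{A continuum of solutions}

Every outflow between those of the two barriers is realized by a solution.

\begin{thm}[Non-uniqueness]\label{thm:nonunique}
Let $n\ge2$ and $|m-1|>\cos\vartheta$. There exist a bounded smooth domain $\Omega\subset\R^n$, a time $T>0$, a matrix $A\in C^\infty([0,T]\times\Omega)$ satisfying \textup{(A1)} and \textup{(A2)}, an initial datum $\rho_0$ with $\rho_0^m\in C^\infty(\overline\Omega)$, and numbers $0<\mathsf m_1<\mathsf m_2$ with the following property. For each $\mathsf m\in[\mathsf m_1,\mathsf m_2]$ there is a weak solution $\rho$ of \eqref{eq:pme} with $\rho(0)=\rho_0$ and
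\[
\int_\Omega\rho(t)\,dx=\int_\Omega\rho_0\,dx-\mathsf m\,t\qquad(0\le t\le T).
\]
These solutions are continuous on $[0,T]\times\overline\Omega$ and smooth in $(0,T)\times\Omega$, and $\rho^m$ is comparable to the distance to $\partial\Omega$.
\end{thm}

\begin{proof}
We use the objects from Proposition~\ref{prop:barriers} and set $\rho_0:=b(u_0)$.

\step{Step 1: Passage from $\Sigma$ to a domain in $\R^n$.}
Embed $\T^{n-1}$ as a smooth hypersurface in $\R^n$. Let $(r,y)$ be normal coordinates on one side of it, with Jacobian $\mathcal J(r,y)>0$. In the coordinates $x=\int_0^r\mathcal J(r',y)\,dr'$ and $y$, Lebesgue measure becomes $dx\,dy$. After a dilation of $\R^n$, we obtain a volume-preserving diffeomorphism $\Phi$ of $\overline\Sigma$ onto the closure of a bounded smooth domain $\Omega$. It transforms the equation into one of the same form with coefficients $D\Phi\,A\,D\Phi^{\top}$, and these again satisfy (A1) and (A2). Thus, we may work on $\Sigma$.

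\step{Step 2: Problems with prescribed outflow.}
Fix $F\in[1,1+\delta]$ and let $\Sigma_j:=(x_j,4-x_j)\times\T^{n-1}$, $j\ge1$, with outer normal $\mathbf n$. Consider
\begin{equation}\label{eq:neumann}
\begin{cases}
\cP u^j=0&\text{in }(0,T]\times\Sigma_j,\\
-A\nabla u^j\cdot\mathbf n=F&\text{on }(0,T]\times\partial\Sigma_j,\\
u^j(0)=u_0^j&\text{in }\Sigma_j .
\end{cases}
\end{equation}
Here $u_0^j$ is a smooth modification of $u_0$ near $\partial\Sigma_j$ that satisfies the boundary condition and $u_-(0)<u_0^j<u_+(0)$. We arrange that $u_0^j=u_0$ on $\Sigma_{j-1}$.

On $[0,T]\times\overline{\Sigma_j}$, the barriers take values in a compact subinterval of $(0,\infty)$. We modify $b$ outside a neighbourhood of this interval, so that it becomes smooth on $\R$ and affine with positive slope near $\pm\infty$. Then \eqref{eq:neumann} is a uniformly parabolic quasilinear problem with smooth coefficients and compatible conormal data. Such a problem has a classical solution \cite[Ch.~V, \S7]{LSU}.

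We claim that
\begin{equation}\label{eq:trapped}
u_-<u^j<u_+ ,
\end{equation}
so that the modification of $b$ has no effect. Suppose that $u^j$ touches $u_+$ for the first time at some point. If this point is interior, then $0=\cP u^j\ge\cP u_+$ there, contradicting (3). If it lies on $\{x=x_j\}$, then $F=d\,\partial_xu^j\le d\,\partial_xu_+$, contradicting (4). The other boundary component is symmetric. The same argument with reversed inequalities applies to $u_-$.

Integrating the equation against $1$ and against $u^j$ gives
\begin{equation}\label{eq:mass}
\int_{\Sigma_j}b(u^j(t))=\int_{\Sigma_j}b(u^j_0)-2(2\pi)^{n-1}Ft
\end{equation}
and, since the boundary term has the favourable sign,
\begin{equation}\label{eq:energy}
\lambda\int_0^T\int_{\Sigma_j}|\nabla u^j|^2\le\frac q{q+1}\int_{\Sigma_j}(u_0^j)^{q+1}\le C .
\end{equation}

\step{Step 3: Passage to the limit.}
By \eqref{eq:trapped}, on each compact subset of $[0,T]\times\Sigma$ the functions $\rho^j:=b(u^j)$ lie between two positive constants. They solve linear equations with coefficients $m(\rho^j)^{m-1}A$, which are uniformly elliptic there. By the De Giorgi--Nash theorem \cite[Ch.~III, \S10]{LSU}, they are locally equicontinuous up to $t=0$. A subsequence converges locally uniformly to a function $\rho$ with $\rho(0)=\rho_0$.

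By \eqref{eq:energy}, we have $u:=\rho^m\in L^2(0,T;H^1(\Sigma))$, and the equation passes to the limit in the sense of distributions. By \eqref{eq:trapped} and (2), $u$ is comparable to $\bar x$. Hence, $u\in L^2(0,T;H^1_0(\Sigma))$ and $\rho$ is continuous on $[0,T]\times\overline\Sigma$. Thus, $\rho$ is a weak solution. It is smooth inside by Schauder theory, since the equation does not degenerate there. Finally, dominated convergence in \eqref{eq:mass} gives the mass identity with $\mathsf m=2(2\pi)^{n-1}F$.
\end{proof}

Together with Theorem~\ref{thm:unique}, this yields the announced characterization.

\begin{cor}
Let $n\ge2$, $m>0$ and $\vartheta\in[0,\pi/2)$. Weak solutions of \eqref{eq:pme} are determined by their initial values, for all bounded Lipschitz domains and all $A$ satisfying \textup{(A1)} and \textup{(A2)}, if and only if $|m-1|\le\cos\vartheta$.
\end{cor}

\begin{rem}
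For the class of symmetric matrices the condition is $m\le2$. For the class of all real elliptic matrices, only the linear case $m=1$ remains.
\end{rem}

\subsection{Sign-changing solutions on full space}

The boundary can be replaced by a nodal set.

\begin{cor}
Let $n\ge2$ and $|m-1|>\cos\vartheta$. There are $T>0$ and a matrix $A$ on $(0,T)\times\R^n$ satisfying \textup{(A1)} and \textup{(A2)} such that
\[
\partial_t\rho=\div\big(A\nabla(|\rho|^{m-1}\rho)\big)
\]
has a continuum of distributional solutions with the same initial value. They are continuous on $[0,T]\times\R^n$, periodic in space, and satisfy $|\rho|^{m-1}\rho\in L^2(0,T;H^1_{\mathrm{loc}})$.
\end{cor}

\begin{proof}
Take the solutions constructed on $\Sigma$ and extend them oddly across $x=0$. Extend the coefficients by $A(t,-x,y):=\mathsf RA(t,x,y)\mathsf R$, and extend everything with period $8$ in $x$. The stated regularity holds because the solutions vanish at $x=0$ and $x=4$.

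It suffices to check the equation against periodic test functions. The part of such a function that is even in $x$ contributes nothing, by symmetry. The odd part vanishes at $x=0$ and $x=4$, so it is an admissible test function for the Dirichlet problem on $\Sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} G.~Akagi and T.~Oka, \emph{Space-time homogenization for nonlinear diffusion}, J. Differential Equations \textbf{358} (2023), 386--456; arXiv:2007.09977.

\bibitem{AL} H.~W. Alt and S.~Luckhaus, \emph{Quasilinear elliptic-parabolic differential equations}, Math. Z. \textbf{183} (1983), 311--341.

\bibitem{AC} N.~Andr\'e and M.~Chipot, \emph{A remark on uniqueness for quasilinear elliptic equations}, Banach Center Publ. \textbf{33} (1996), 9--18.

\bibitem{AE} P.~Auscher and M.~Egert, \emph{A universal variational framework for parabolic equations and systems}, Calc. Var. Partial Differential Equations \textbf{62} (2023), Paper No.~249.

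\bibitem{BMV} S.~Bechtel, C.~Mooney and M.~Veraar, \emph{Counterexamples to maximal regularity for operators in divergence form}, Arch. Math. (Basel) \textbf{123} (2024), 199--209.

\bibitem{BLP} A.~Bensoussan, J.-L. Lions and G.~Papanicolaou, \emph{Asymptotic analysis for periodic structures}, North-Holland, Amsterdam, 1978.

\bibitem{BS} V.~B\"ogelein and M.~Strunk, \emph{A comparison principle for doubly nonlinear parabolic partial differential equations}, Ann. Mat. Pura Appl. \textbf{203} (2024), 779--804.

\bibitem{CJM} G.~Chmaycem, M.~Jazar and R.~Monneau, \emph{A new contraction family for porous medium and fast diffusion equations}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 805--815.

\bibitem{DF} E.~DiBenedetto and A.~Friedman, \emph{H\"older estimates for nonlinear degenerate parabolic systems}, J. Reine Angew. Math. \textbf{357} (1985), 1--22.

\bibitem{Ka} S.~Kaplan, \emph{Abstract boundary value problems for linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{20} (1966), 395--419.

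\bibitem{LSU} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov and N.~N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Transl. Math. Monogr. 23, Amer. Math. Soc., Providence, 1968.

\bibitem{Ni} L.~Niebel, \emph{Lions' maximal regularity problem for divergence-form differential operators: failure at the $\frac12$-H\"older endpoint}, arXiv:2608.11194 (2026).

\bibitem{Ot} F.~Otto, \emph{$L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations}, J. Differential Equations \textbf{131} (1996), 20--38.

\bibitem{PV} M.~M. Porzio and V.~Vespri, \emph{H\"older estimates for local solutions of some doubly nonlinear degenerate parabolic equations}, J. Differential Equations \textbf{103} (1993), 146--178.

\bibitem{Va} J.~L. V\'azquez, \emph{The porous medium equation. Mathematical theory}, Oxford University Press, Oxford, 2007.

\end{thebibliography}

\end{document}
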